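# Sharp modulational stability of finite-gap solutions of KdV on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-gap solution of the Korteweg–de Vries equation, periodic or quasi-periodic, is modulationally stable for all time under small $H^{-1}(\mathbb R)$ perturbations. Nonlocalized initial phases are also allowed. Stability fails in $H^s$ for every $s<-1$. The $L^2$ norm of the phase grows at most linearly, and no prescribed sublinear rate is valid. This extends the $H^2$ stability theorem of Bukieda and de Rijk for cnoidal waves, solves their problem on modulational data, and disproves their conjectured $t^{1/2}$ bound.

## 1. Introduction and results

We consider real solutions of
$$q_t=-q_{xxx}+6qq_x,\qquad x\in\mathbb R.$$
The substitution $u=-6q$ gives the normalization of [BdR]. Fix $n\ge1$ and $E_0<\dots<E_{2n}$, and let
$$\Sigma=[E_0,E_1]\cup\dots\cup[E_{2n-2},E_{2n-1}]\cup[E_{2n},\infty).$$
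The finite-gap solutions with spectrum $\Sigma$ are $V(\theta+kx+\omega t)$, $\theta\in\mathbb R^n$. The vectors $k,\omega\in\mathbb R^n$ and the real-analytic function $V$ on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ are determined by $\Sigma$. For $n=1$ these solutions are exactly the cnoidal waves. For $n\geq2$ they are in general not periodic in $x$.

**Previous results.** Stability under periodic perturbations is known for cnoidal waves [McK, ABS, DK] and for periodic finite-gap solutions [ND]. On the line, Rodrigues [R] proved linear modulational stability of cnoidal waves. Mikikits-Leitner and Teschl [MT] obtained long-time asymptotics for rapidly decaying perturbations of finite-gap solutions, but no stability estimate.

The strongest nonlinear stability result on the line that I know of is due to Bukieda and de Rijk [BdR]. For $n=1$ and perturbations $v_0\in H^3$ that are small in $H^2$, they construct a phase $\varphi$ with
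$$\|q(t)-V(kx+\omega t+\varphi)\|_{H^2}+\|\nabla_{t,x}\varphi(t)\|_{H^j}+\frac{\|\varphi(t)\|_{L^2}}{1+t}\le C_j\|v_0\|_{H^2}.$$
They obtain the $H^s$ analogue for integers $s\ge3$ under smallness in $H^s$. They conjecture that $1+t$ can be replaced by $(1+t)^{1/2}$, and they leave nonlocalized initial phases open [BdR, §5.3].

**Theorem 1.** *There is $\delta=\delta(\Sigma)>0$ with the following property. Let*
$$q(0,x)=V(kx+\varphi_0(x))+v_0(x),\qquad \epsilon:=\|v_0\|_{H^{-1}}+\|\varphi_0'\|_{L^2}\le\delta,$$
*where $\varphi_0:\mathbb R\to\mathbb R^n$. Assume that $\varphi_0$ is constant or that $v_0\in H^1$. Then there is a smooth $\varphi:\mathbb R^2\to\mathbb R^n$ such that the global solution $q$ and the remainder $w=q-V(kx+\omega t+\varphi)$ satisfy*
$$\|w(t)\|_{H^{-1}}+\|\nabla_{t,x}\varphi(t)\|_{H^j}+\frac{\|\varphi(t)-\varphi_0\|_{L^2}}{1+|t|}\le C_j\,\epsilon \tag{1.1}$$
*for all $t\in\mathbb R$ and $j\ge0$. For every integer $s\ge-1$, with no further smallness assumption,*
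$$\|w(t)\|_{H^s}\le C_s\epsilon_s,\qquad \epsilon_s:=\|v_0\|_{H^s}+\|\varphi_0'\|_{H^{\max(s-1,0)}}. \tag{1.2}$$
*Moreover, for every interval $I$ with $|I|\ge1$,*
$$\inf_{\theta\in\mathbb T^n}\|q(t)-V(\theta+kx)\|_{H^s(I)}\le C_s|I|\,\epsilon_s. \tag{1.3}$$

The hypothesis "$\varphi_0$ is constant or $v_0\in H^1$" serves only to make a known well-posedness theorem applicable. The case $n=1$, $s=2$, $\varphi_0=0$ contains the main theorem of [BdR]. The case $n=1$, $s=2$ with general, possibly unbounded, $\varphi_0$ solves the problem in their §5.3.

**Theorem 2.** *Let $\varphi_0$ be constant, let $Q=V(kx+\omega t+\varphi_0)$, and let $q$ be the solution with $q(0)=Q(0)+v_0$.*

*(a) Let $s\ge-1$ and let $\sigma(t)\ge1$ satisfy $\sigma(t)=o(t)$. For all $v_0$ in a dense $G_\delta$ subset of $H^s$, every $\varphi$ with $\sup_{t\ge 0}\|q(t)-V(kx+\omega t+\varphi)\|_{H^{-1}}<\infty$ satisfies*
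$$\limsup_{t\to\infty}\|\varphi(t)-\varphi_0\|_{L^2}/\sigma(t)=\infty .$$

*(b) Let $s<-1$ and $K>0$. There are $v_0\in C_c^\infty$ and $t\in(0,1/K)$ such that $\|v_0\|_{H^s}<1/K$, while $\|q(t)-V\circ\theta\|_{H^s}>K$ for every measurable $\theta:\mathbb R\to\mathbb R^n$.*

Part (a) with $n=1$, $s=3$ and $\sigma=(1+t)^{1/2}$ disproves the conjecture of [BdR]. It does not exclude a $t^{1/2}$ bound under additional spatial decay assumptions.

**Method and credit.** The main new tool is an explicit, pointwise nonnegative conserved density (Section 6). It controls the distance to the modulated waves in a weak norm. Relative energies (Section 7) then control high frequencies.

The density was suggested by the Killip–Simon functional [KS] and the "magic formula" for Jacobi matrices [DKS, Y]. The use of resolvent conservation laws at $H^{-1}$ regularity follows Killip and Vişan [KV1, KV2]. The polynomials in Section 4 are modelled on those of the Neumann system [Mu]. The passage to higher norms follows the idea of [BLN]. Theorem 2(a) is a nonlinear form of the secular growth present in the linear theory [R], and 2(b) is an analogue of Molinet's ill-posedness theorem [Mo]. Unlike the nonlinear argument of [BdR], our proof uses integrability throughout.

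## 2. Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm, $H^\infty=\bigcap_jH^j$, a prime for $\partial_x$, and a dot for $\partial_z$. Implicit constants depend on $\Sigma$ and on the Sobolev indices involved. We often use that $L^1+L^2\subset H^{-1}$, and that a bounded function with derivative in $L^\infty+L^2$ is a multiplier on $H^{\pm1}$. Fix an even nonnegative $\varsigma\in C_c^\infty$ with integral $1$.

### Finite-gap theory

We use the following classical facts; see [DMN] and [GH, Chapter 1]. Let $R(z)=\prod_{i=0}^{2n}(z-E_i)$. For a function $A$ on $\mathbb T^n$, write $A_x=k\cdot\nabla A$ and $A_t=\omega\cdot\nabla A$.

**(T1)** The Abel map is an analytic diffeomorphism onto $\mathbb T^n$ from
$$\mathcal T=\{(\mu_l,\nu_l)_{l=1}^n:\ \mu_l\in[E_{2l-1},E_{2l}],\ \nu_l^2+R(\mu_l)=0\}\subset\mathbb R^{2n}.$$
Denote its inverse by $\bar\xi=(\bar\mu_l,\bar\nu_l)_l$ and put $\bar F(z)=\prod_l(z-\bar\mu_l)$. Then $V=\sum E_i-2\sum\bar\mu_l$, and
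$$(\bar\mu_l,\bar\nu_l)_x=\frac{(-2\bar\nu_l,\ \dot R(\bar\mu_l))}{\dot{\bar F}(\bar\mu_l)},\qquad (\bar\mu_l,\bar\nu_l)_t=(2V+4\bar\mu_l)(\bar\mu_l,\bar\nu_l)_x. \tag{2.1}$$

**(T2)** With $\bar G=\frac12\bar F_x$ and $\bar H=\bar G_x+(z-V)\bar F$,
$$\bar F\bar H-\bar G^2=R,\qquad \bar F_t=(2V+4z)\bar F_x-2V_x\bar F. \tag{2.2}$$
The operator $-\partial_x^2+V(\theta+kx)$ has spectrum $\Sigma$. Its diagonal Green's function is $\bar g=\bar F/(2y)$, evaluated at $\theta+kx$. Here $y(z)$ is the branch of $\sqrt{-R}$ on $\mathbb C\setminus\Sigma$ with $y\sim z^n\sqrt{-z}$ as $z\to-\infty$.

**(T3)** The higher KdV flows are linear on $\mathbb T^n$: for each coefficient $P$ of $\bar F$ there is $\omega_P\in\mathbb R^n$ with $P_x=\omega_P\cdot\nabla V$.

### Well-posedness

Put $\operatorname{Res}U=U_t+U_{xxx}-6UU_x$.

**(W1)** (Palacios [P].) Suppose that $U$ and all its derivatives are bounded on $\mathbb R^2$, and that $\operatorname{Res}U\in L^\infty_tH^j$ for all $j$. Then KdV is globally well-posed in $U+H^s$ for $s\ge1$, with uniqueness in $U+L^\infty_{\rm loc}H^s$.

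This applies to $U=V(kx+\omega t+\varphi_0(x))$ when $\varphi_0'\in H^\infty$. In particular, data in $U(0)+H^\infty$ give solutions in $U+C^\infty_tH^\infty$.

**(W2)** (Laurens [L, Theorems 1.2 and 1.3].) If $Q$ is an admissible solution, the classical flow extends to a jointly continuous global flow on $Q+H^{-1}$.

To state admissibility, let $Q_\kappa$ be the evolution of $Q(0)$ under
$$q_t=\partial_x\big(16\kappa^5g(x;-\kappa^2,q)+4\kappa^2q\big),$$
where $g$ is the diagonal Green's function. The requirements, on bounded time intervals, are:

- $Q$ is bounded in $W^{2,\infty}$;
- $Q_\kappa$ is bounded in $W^{4,\infty}$, uniformly for large $\kappa$;
- $Q_\kappa-Q\to0$ in $W^{2,\infty}$ as $\kappa\to\infty$, uniformly also over initial data taken from the orbits $Q_\varkappa$, $\varkappa\ge\kappa$.

Finite-gap solutions are admissible. Indeed, let $P_1,P_2$ be the first two elementary symmetric functions of the $\bar\mu_l$. We have
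$$16\kappa^5\bar g(-\kappa^2)=8\kappa^4\prod_l(1+\bar\mu_l/\kappa^2)\prod_i(1+E_i/\kappa^2)^{-1/2}.$$
Hence, up to a constant, $16\kappa^5\bar g+4\kappa^2V$ equals $8P_2-4P_1\sum E_i$ plus a linear combination of the coefficients of $\bar F$ with weights $O(\kappa^{-2})$. By (2.1), $V_t=(8P_2-4P_1\sum E_i)_x$. So (T3) gives $Q_\kappa=V(\theta+kx+\omega_\kappa t)$, where $\omega_\kappa=\omega+O(\kappa^{-2})$ is independent of $\theta$. All three requirements follow.

## 3. Weyl solutions

A **pair** $(q,\theta)$ consists of $q:\mathbb R\to\mathbb R$ and $\theta:\mathbb R\to\mathbb R^n$ such that
$$w:=q-V\circ\theta\in H^\infty,\qquad \eta:=\theta'-k\in H^\infty .$$
Its size is $N=N(q,\theta)=\|w\|_{H^{-1}}+\|\eta\|$. It is **small** if $N$ is below a threshold depending only on $\Sigma$. All pairs in Sections 3–7 are small.

An **evolving pair** is a family of small pairs on a time interval such that $q$ solves KdV, $\theta_t=\omega$, and $w\in C^\infty_tH^\infty$.

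Write $w=h'+h$ with $h\in H^\infty$. Then $\|h\|=\|w\|_{H^{-1}}$ and $\|h\|_{H^{-1}}=\|w\|_{H^{-2}}$. Put $\hat\psi=(\psi,\psi'-h\psi)^T$. The equation $-\psi''+q\psi=z\psi$ becomes
$$\hat\psi'=\begin{pmatrix}h&1\\ V\circ\theta-z+h-h^2&-h\end{pmatrix}\hat\psi. \tag{3.1}$$
For a sufficiently small fixed $c>0$, let
$$\gamma=e^{-c|\cdot|}*(|\eta|+|h|+h^2).$$
Then $\|\gamma\|+\|\gamma\|_\infty\lesssim N$, and $\gamma\to0$ at $\pm\infty$.

The next lemma is used for only finitely many values of $z$, fixed in terms of $\Sigma$.

**Lemma 3.** *Fix real $z\notin\Sigma$. For a small pair, the equation $-\psi''+q\psi=z\psi$ has real solutions $\psi_\pm$ with $\psi_+\psi_-'-\psi_+'\psi_-=1$ and*
$$|\hat\psi_\pm(x\pm\tau)|\lesssim e^{-c\tau}|\hat\psi_\pm(x)|\quad(\tau\ge0),\qquad |\hat\psi_+\hat\psi_-^T-M\circ\theta|\lesssim\gamma .$$
*Here $M(\vartheta)$ is the matrix $(\psi_+,\psi_+')^T(\psi_-,\psi_-')$ at $x=0$ for the potential $V(\vartheta+kx)$.*

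*Proof.* The entries of $M$ are $\bar g$, $\frac12(\bar g_x\pm1)$ and $\frac12\bar g_{xx}+(z-V)\bar g$. So the two Weyl lines, which are its column and row spaces, are smooth on $\mathbb T^n$. They are transversal. Choose smooth spanning vectors $u_\pm$ on $\mathbb R^n$, periodic up to sign. Invariance of the lines gives
$$\begin{pmatrix}0&1\\V-z&0\end{pmatrix}u_\pm-(u_\pm)_x=\lambda_\pm u_\pm$$
with $\lambda_\pm$ smooth on $\mathbb T^n$.

Weyl solutions decay together with their derivatives. Hence $\int_0^T\lambda_+(\vartheta+k\tau)\,d\tau\to-\infty$ for each $\vartheta$. By compactness there is $T_0$ such that, for each $\vartheta$, this integral is below $-1$ for some $T\in[1,T_0]$. Concatenating such intervals shows that the average of $\lambda_+$ over $[0,T]$ is uniformly negative for large $T$. Multiplying $u_+$ by
$$\exp\Big(-\int_0^T(1-\tau/T)\lambda_+(\vartheta+k\tau)\,d\tau\Big)$$
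replaces $\lambda_+$ by this average. We treat $u_-$ in the same way, and so may assume $\mp\lambda_\pm\ge2c$.

Write $\hat\psi=Z_1u_+(\theta)+Z_2u_-(\theta)$. Then (3.1) reads $Z'=(\operatorname{diag}(\lambda_+,\lambda_-)+\mathcal R)Z$, with $|\mathcal R|\lesssim|\eta|+|h|+h^2$. The Riccati equation for $\zeta=Z_2/Z_1$ is solved by a fixed point of
$$\zeta(x)=-\int_x^\infty e^{-\int_x^\tau(\lambda_--\lambda_+)}\big[\mathcal R_{21}+(\mathcal R_{22}-\mathcal R_{11})\zeta-\mathcal R_{12}\zeta^2\big](\tau)\,d\tau .$$
For small $N$ this is a contraction on the unit ball of $C_b(\mathbb R)$, and $|\zeta|\lesssim\gamma$.

Since $Z_1'/Z_1=\lambda_++O(|\mathcal R|)$ and $\int_x^{x+\tau}|\mathcal R|\lesssim N(1+\tau)$, the resulting solution $\psi_+$ has the stated decay. Construct $\psi_-$ symmetrically. Finally, $uv^T/\det(u,v)$ is a smooth function of the transversal lines $\mathbb Ru$ and $\mathbb Rv$. This gives the last estimate. ∎

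The solutions $\psi_\pm$ depend only on $q$, up to the rescaling $(\lambda\psi_+,\lambda^{-1}\psi_-)$. Along an evolving pair we choose them to satisfy the Lax equation
$$\psi_t=(2q+4z)\psi'-q'\psi, \tag{3.2}$$
which is compatible with the Schrödinger equation. For fixed $x$, (3.2) gives a trace-free linear ODE for $(\psi,\psi')$ whose coefficients are bounded uniformly in $x$. It therefore preserves the Wronskian and exponential decay.

## 4. Algebraic identities

Put
$$R_+=\prod_{l=0}^n(z-E_{2l}),\qquad R_-=\prod_{l=1}^n(z-E_{2l-1}),\qquad \Pi=R_++\tfrac14R_- .$$
Sign changes show that $\Pi$ has simple zeros $c_0<E_0$ and $c_j\in(E_{2j-1},E_{2j})$, $1\le j\le n$. Thus
$$\frac{R_-}{\Pi}=\sum_{j=0}^n\frac{a_j}{z-c_j},\qquad a_j\ne0,\qquad\sum a_j=1 .$$
At $c_j$ we have $-R=R_-^2/4$, and both $y$ and $R_-$ have sign $(-1)^{n-j}$. Hence $2y(c_j)=R_-(c_j)$, and Lagrange interpolation gives
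$$\Pi(z)\sum_j\frac{a_j\bar g(c_j)}{z-c_j}=\bar F(z). \tag{4.1}$$

For a small pair, define vectors $\alpha,\beta\in\mathbb R^{n+1}$ by $\alpha_j=\psi_+(x;c_j)$ and $\beta_j=a_j\psi_-(x;c_j)$. Let $\mathsf C=\operatorname{diag}(c_j)$ and
$$f=\alpha\cdot\beta,\qquad X=\int_x^\infty\alpha\alpha^T,\qquad\rho=\alpha-X\beta,\qquad W_j=\beta_j\rho_j'-\beta_j'\rho_j .$$
Write $[u,v]=\sum_ju_jv_j/(z-c_j)$, and define polynomials in $z$ by
$$F=\Pi\,[\alpha,\beta],\qquad G=\tfrac12F',\qquad H=G'+(z-q)F=\Pi\,(f+[\alpha',\beta']).$$
The quantities $f,W,F,G,H$ depend only on $q$. The coefficient of $z^n$ in $F$ is $f$. For a finite-gap potential, (4.1) shows that $(F,G,H)=(\bar F,\bar G,\bar H)$.

**Lemma 4.** *We have*
$$\rho'=\alpha'+f\alpha-X\beta',\qquad\rho''=(q-\mathsf C)\rho+2f'\alpha,\qquad W_j'=2f'\alpha_j\beta_j, \tag{4.2}$$
$$FH-G^2=R_W:=R+\Pi^2\sum_j\frac{W_j}{z-c_j}. \tag{4.3}$$

*Proof.* Green's formula gives $\mathsf CX-X\mathsf C=\alpha'\alpha^T-\alpha\alpha'^T$. The first identity in (4.2) is immediate. Differentiating it and using $X\mathsf C\beta=\mathsf CX\beta-f\alpha'+(\alpha'\cdot\beta)\alpha$ gives the second. The third follows from the second.

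The same commutator formula gives
$$\begin{aligned}
[\alpha,\beta'][\alpha',\beta]-[\alpha',\beta'][\alpha,\beta]
&=\sum_{i,j}\frac{(c_j-c_i)X_{ij}\beta_i'\beta_j}{(z-c_i)(z-c_j)}=[\beta,X\beta']-[\beta',X\beta]\\
&=f[\alpha,\beta]-\frac{R_-}{\Pi}-\sum_j\frac{W_j}{z-c_j}.
\end{aligned}$$
The last step uses $[\alpha,\beta']-[\alpha',\beta]=R_-/\Pi$. Therefore
$$\frac{G^2-FH}{\Pi^2}=\frac{R_-^2}{4\Pi^2}-\frac{R_-}{\Pi}-\sum_j\frac{W_j}{z-c_j}.$$
This is (4.3), because $R_-\Pi-R_-^2/4=R$. ∎

## 5. Construction of the phase

**Lemma 5.** *For a small pair, $\|W\|_{H^1}\lesssim N$. There is $\theta^\sharp\in\theta+H^\infty$ with $\|\theta^\sharp-\theta\|\lesssim N$ such that $w^\sharp=q-V\circ\theta^\sharp$ and $\eta^\sharp=(\theta^\sharp)'-k$ satisfy*
$$\|\eta^\sharp\|_{H^j}\lesssim\|W\|,\qquad\|w^\sharp\|_{H^{-1}}\lesssim\|W\|_{H^1},\qquad\|w^\sharp\|_{H^{-2}}\lesssim\|W\|+\|W\|_{H^1}^2. \tag{5.1}$$
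*Small pairs with the same $q$, whose phases differ by an element of $H^\infty$, give the same $\theta^\sharp$. Along an evolving pair, $\theta^\sharp$ is smooth in $(t,x)$ and*
$$\|\theta^\sharp_t-\omega\|_{H^j}\lesssim\|W\|_{H^1}. \tag{5.2}$$

*Proof.* **Size of $W$.** Replace $\alpha',\beta'$ by $\alpha'-h\alpha,\ \beta'-h\beta$ in the bracket formulas for $F,G,H$. Lemma 3 then gives, coefficientwise,
$$(F,\ G-hF,\ H-2hG+h^2F)=(\bar F,\bar G,\bar H)\circ\theta+O(\gamma). \tag{5.3}$$
This replacement leaves $FH-G^2$ unchanged. So (2.2) and (4.3) imply $|W|\lesssim\gamma$.

The $z^n$ coefficients in (5.3) give $|f-1|\lesssim\gamma$ and $|f'|\lesssim|h|+\gamma$. Since $\alpha_j\beta_j$ is bounded, (4.2) gives $\|W\|_{H^1}\lesssim N$. The leading coefficient in (4.3) gives
$$f^2=1+\sum_jW_j,\qquad\text{hence}\qquad|f-1|\lesssim|W|,\quad|f'|\lesssim|W'|. \tag{5.4}$$

**Approximate Dubrovin equations.** By (5.3), $F$ has simple real zeros $\mu_l$ near $\bar\mu_l(\theta)$. Put $\nu_l=G(\mu_l)=(G-hF)(\mu_l)$ and $\xi=(\mu_l,\nu_l)_l$. Then $|\xi-\bar\xi\circ\theta|\lesssim\gamma$.

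By (4.3), $\nu_l^2+R(\mu_l)=O(|W|)$. As $R$ has simple zeros, the equations defining $\mathcal T$ have independent gradients. Hence $\operatorname{dist}(\xi,\mathcal T)\lesssim|W|$.

At $z=\mu_l$ we have $G'=H$ and $\dot R_W=\dot FH-2G\dot G$. Implicit differentiation therefore gives
$$(\mu_l,\nu_l)'=\frac{(-2\nu_l,\ \dot R_W(\mu_l))}{f\prod_{i\ne l}(\mu_l-\mu_i)}. \tag{5.5}$$
By (5.4), the right side is a smooth function of $(\xi,W)$. On $\mathcal T\times\{0\}$ it is the first vector field in (2.1).

Let $\pi$ be the nearest-point projection onto $\mathcal T$ followed by the Abel map. Let $\Theta:\mathbb R\to\mathbb R^n$ be the lift of $\pi(\xi)$ with $|\Theta-\theta|\lesssim\gamma$. It is the unique continuous lift with $\Theta-\theta\to0$ at infinity. From (5.5),
$$|\Theta'-k|+|\xi-\bar\xi\circ\Theta|\lesssim|W|. \tag{5.6}$$

**Trace formula.** The left side of (4.3) is $\frac12FF''-\frac14F'^2+(z-q)F^2$. Comparing coefficients of $z^{2n}$ gives
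$$\tfrac12ff''-\tfrac14f'^2-f^2\Big(q+2\sum\mu_l\Big)=-\sum E_i+O(|W|).$$
With (5.4) and (5.6), this becomes
$$q-V\circ\Theta=\tfrac12(\log f)''+\frac{f'^2}{4f^2}+O(|W|). \tag{5.7}$$

Set $\theta^\sharp=\varsigma*\Theta$. Then $\|\theta^\sharp-\Theta\|\lesssim\|\Theta'-k\|\lesssim\|W\|$. Also
$$\theta^\sharp-\theta=\varsigma*(\Theta-\theta)+(\varsigma*\theta-\theta)$$
lies in $H^\infty$ and has $L^2$ norm $O(N)$. Now (5.1) follows from (5.4), (5.6) and (5.7). Uniqueness of the lift gives the asserted independence of $\theta$.

**Time derivative.** Along an evolving pair, $\xi$ and $\Theta$ are smooth in $(t,x)$. By (3.2),
$$F_t=(2q+4z)F'-2q'F-4f'\Pi,\qquad G_t=(2q+4z)G'-q''F-2f''\Pi .$$
Hence, with all polynomials evaluated at $\mu_l$,
$$(\mu_l,\nu_l)_t=(2q+4\mu_l)(\mu_l,\nu_l)'+\frac{4f'\Pi}{\dot F}\,(1,\dot G)-(0,\,2f''\Pi).$$
By (5.3), $|\dot G|\lesssim1+|h|$. Insert (5.5)–(5.7) and compare with (2.1) to obtain
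$$\Theta_t-\omega=b(\xi,W)f''+O\big(|W|+(1+|h|+|f'|)|f'|\big),$$
where $b$ is smooth. The function $b(\xi,W)$ is bounded and its derivative is $O(1+|W'|)$, so it is a multiplier on $H^{-1}$. Thus $\|\Theta_t-\omega\|_{H^{-1}}\lesssim\|W\|_{H^1}$. Convolving with $\varsigma$ gives (5.2). ∎

## 6. A nonnegative conserved density

Define
$$\mathfrak e=\rho^TX^{-1}\rho=\alpha^TX^{-1}\alpha-2f+\beta^TX\beta,\qquad\mathcal E(q)=\int_{\mathbb R}\mathfrak e\,dx .$$
These do not depend on the normalization of the Weyl solutions.

**Lemma 6.** *For a small pair, $X$ is positive definite and*
$$\|W\|_{H^{-1}}^2\lesssim\mathcal E(q)\lesssim N^2. \tag{6.1}$$
*Along an evolving pair, $\mathcal E$ is constant.*

*Proof.* **The Gram matrix.** Let $A_j=|\hat\alpha_j|$. Lemma 3 gives $|\hat\beta_j|\lesssim1/A_j$ and $|X_{ij}|\lesssim A_iA_j$. We claim that
$$X\gtrsim\operatorname{diag}(A_j^2). \tag{6.2}$$
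Apply Gronwall's inequality to (3.1) on $[x,x+1]$. It shows that $\alpha_j(x+\cdot)/A_j(x)$ is uniformly $O(N)$-close on $[0,1]$ to a solution of
$$-\psi''+V(\theta(x)+k\,\cdot)\psi=c_j\psi$$
with unit Cauchy data. Such solutions, for the distinct energies $c_j$, are linearly independent on $[0,1]$. By compactness of the set of phases and Cauchy data, their Gram matrices are uniformly positive. This proves (6.2) for small $N$.

**Lower bound.** Cauchy–Schwarz gives $|\rho_j|\le(X_{jj}\mathfrak e)^{1/2}$. Therefore $|\beta_j\rho_j|\lesssim\mathfrak e^{1/2}$ and $|\beta_j'\rho_j|\lesssim(1+|h|)\mathfrak e^{1/2}$. Since $W_j=(\beta_j\rho_j)'-2\beta_j'\rho_j$, the first inequality in (6.1) follows.

**Upper bound.** Put $\tilde W_j=\alpha_j\rho_j'-\alpha_j'\rho_j$. This is $O((1+|h|)A_j^2)$, so it vanishes at $+\infty$. By (4.2), $\tilde W_j=-2\int_x^\infty f'\alpha_j^2$. Solving the two Wronskian relations for $(\rho_j,\rho_j')$ gives $a_j\hat\rho_j=\tilde W_j\hat\beta_j-W_j\hat\alpha_j$. Thus
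$$|\hat\rho_j|/A_j\lesssim|W|+e^{-c|\cdot|}*|f'|. \tag{6.3}$$
Together with (6.2), this gives $\mathcal E\lesssim\|W\|_{H^1}^2\lesssim N^2$.

**Conservation.** Let $u,v$ solve the Schrödinger equation and (3.2) at energies $z,\tilde z$. Direct differentiation gives
$$(uv)_t=J(u,v)',\qquad J(u,v)=(4z+4\tilde z-2q)uv+4u'v' .$$
Let $J^\alpha=(J(\alpha_i,\alpha_j))_{i,j}$, and define $J^\beta$ likewise. Then $X_t=-J^\alpha$. Since $\alpha^TX^{-1}\alpha=-(\log\det X)'$, we have
$$(\alpha^TX^{-1}\alpha)_t=\big(\operatorname{tr}X^{-1}J^\alpha\big)'.$$
Also
$$(\beta^TX\beta)_t=\big(\operatorname{tr}XJ^\beta\big)'+\alpha^TJ^\beta\alpha-\beta^TJ^\alpha\beta .$$
The last two terms equal $4(\alpha\cdot\beta')^2-4(\alpha'\cdot\beta)^2=4f'$, because $\alpha\cdot\beta'-\alpha'\cdot\beta=\sum a_j=1$. Hence $\mathfrak e_t=\mathcal J'$, where
$$\begin{aligned}
\mathcal J&=\operatorname{tr}X^{-1}J^\alpha-2\sum_jJ(\alpha_j,\beta_j)+\operatorname{tr}XJ^\beta+4f\\
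&=-2q\,\mathfrak e+8\big(\alpha^T\mathsf CX^{-1}\rho-\beta^T\mathsf C\rho\big)+4(\rho'-f\alpha)^TX^{-1}(\rho'-f\alpha)+4f .
\end{aligned}$$

As $x\to\pm\infty$, (6.3) gives $|\rho_j|+|\rho_j'|=o(A_j)$. Moreover $f\to1$ and $\alpha^TX^{-1}\alpha=f+\alpha^TX^{-1}\rho\to1$. So $\mathcal J\to8$ at both ends. The same estimates show that $\mathcal J$ is bounded, locally uniformly in time. Integrating $\mathfrak e_t=\mathcal J'$ over expanding rectangles proves conservation. ∎

## 7. Relative energies

Fix distinct $z_0,\dots,z_{n+2}<E_0$. In this section $z$ is either one of the $z_i$ or the formal variable $-\kappa^2$. In the formal case all quantities are Laurent series in $\kappa^{-1}$.

For $z=z_i$ we have $\bar g>0$, so Lemma 3 shows that $\psi_+$ has no zeros. Put $m=\psi_+'/\psi_+$. Then
$$m'+m^2=q-z,\qquad m_t=\big((2q+4z)m-q'\big)', \tag{7.1}$$
the second equation holding along evolving pairs.

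In the formal case, let $m=-\kappa+\sum_{p\ge1}m_p[q]\kappa^{-p}$ be the unique series of this form that solves the first equation. Thus
$$m_1=-q/2,\qquad 2m_{p+1}=m_p'+\sum_{i=1}^{p-1}m_im_{p-i}.$$
The second equation in (7.1) also holds, since the injective operator $\partial_x+2m$ maps both sides to $q_t$.

On the torus, $m$ equals
$$\bar m=\frac{\bar g_x-1}{2\bar g}=\frac{\bar G-y}{\bar F}.$$
In the formal case this follows from (2.2) and uniqueness.

For an integer $s\ge-1$, define
$$\ell_s[A]=\big(\text{coefficient of }\kappa^{-2s-3}\text{ in }A(-\kappa^2)\big)+\sum_{i=0}^{n+2}b_iA(z_i).$$
Choose the constants $b_i=b_i(s)$, by solving a Vandermonde system, so that
$$\ell_s[P/y]=0\quad\text{for all polynomials }P\text{ of degree at most }n+2. \tag{7.2}$$
In particular, $\ell_s[\bar g]=0$.

**Lemma 7.** *The one-form $B=\ell_s[\bar g\,d\bar m]$ on $\mathbb T^n$ is closed, and*
$$B(k)=\ell_s[\bar m],\qquad B(\omega)=\ell_s[(2V+4z)\bar m-V_x].$$

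*Proof.* We have $d\bar g\wedge d\bar m=d\bar F\wedge d\bar G/(2y\bar F)$. Differentiating (2.2) gives
$$2\bar G\,d\bar F\wedge d\bar G=\bar F\,d\bar F\wedge d\bar H .$$
Hence $d\bar F\wedge d\bar G$ vanishes at $z=\bar\mu_l$ whenever $\bar G(\bar\mu_l)=\bar\nu_l\neq0$. By continuity it vanishes there always. It is therefore divisible by $\bar F$, with quotient of degree at most $n-2$. By (7.2), $dB=0$.

By (2.2), $(\bar g_x^2-1)/(2\bar g)=\bar g_{xx}+2(z-V)\bar g$ and $\bar g_t=(2V+4z)\bar g_x-2V_x\bar g$. Differentiating $2\bar g\bar m=\bar g_x-1$ now gives
$$\bar m-\bar g\bar m_x=\tfrac12\bar g_{xx}+2(z-V)\bar g,$$
$$(2V+4z)\bar m-V_x-\bar g\bar m_t=(2V+4z)\big(\bar g_{xx}+2(z-V)\bar g\big)-V_x\bar g_x-\tfrac12\bar g_{xt}.$$
By (7.2), $\ell_s$ annihilates both right sides. ∎

For a small pair, evaluate barred quantities at $\theta(x)$ and put $r=m-\bar m$. For $z=z_i$, Lemma 3 gives $r=h+O(\gamma)$, so $\|r\|\lesssim N$. In the formal case every coefficient of $r$ lies in $H^\infty$. Define
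$$\mathcal K_s(q,\theta)=\int_{\mathbb R}\ell_s\big[\bar gr^2-r\,d\bar g(\eta)\big]\,dx .$$

**Lemma 8.**

*(a) Among small pairs, $\mathcal K_s$ is unchanged when $\theta$ is changed by an element of $H^\infty$. It is constant along evolving pairs.*

*(b) With $D=\|w\|_{H^{-2}}+\|\eta\|+N^2$,*
$$\big|\mathcal K_{-1}+\tfrac12\|w\|_{H^{-1}}^2\big|\lesssim ND .$$

*(c) Let $s\ge0$ and $\epsilon\le1$. If $N\lesssim\epsilon$ and $\|\eta\|_{H^j}\lesssim\epsilon$ for every $j$, then*
$$\|w\|_{H^s}^2\lesssim|\mathcal K_s|+\epsilon^2,\qquad|\mathcal K_s|\lesssim\|w\|_{H^s}^2+\epsilon^2 .$$

*Proof.* (a) Along $\theta(x)$ we have
$$\bar g'=1+2\bar g\bar m+d\bar g(\eta),\qquad r'=w-2\bar mr-r^2-d\bar m(\eta). \tag{7.3}$$
Consequently,
$$(\bar gr)'=r+\bar gw-\bar gr^2+r\,d\bar g(\eta)-\bar g\,d\bar m(\eta).$$
Apply $\ell_s$, and use $\ell_s[\bar g]=0$ and Lemma 7:
$$\ell_s[\bar gr^2-r\,d\bar g(\eta)]=\ell_s[m]-B(\theta')-\ell_s[\bar gr]'.$$
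On $\mathbb R^n$ write $B=dS$, where $S$ is smooth and Lipschitz. Then
$$\mathcal K_s=\lim_{\Lambda\to\infty}\Big(\int_{-\Lambda}^\Lambda\ell_s[m]\,dx-S(\theta(\Lambda))+S(\theta(-\Lambda))\Big).$$
This proves the first assertion.

Along an evolving pair, the time derivative of the expression in parentheses is
$$\Big(\ell_s[(2q+4z)m-q']-B(\omega)\Big)\Big|_{x=-\Lambda}^{x=\Lambda}.$$
It is bounded locally uniformly in time, and by Lemma 7 it tends to zero as $\Lambda\to\infty$. This proves conservation.

(b) Fix $z=z_i$ and put $u=\bar g(r-h)$. By (7.3) and $w=h'+h$,
$$u'-u/\bar g=\bar g(1-2\bar m)h+O\big(r^2+|\eta|+|r-h||\eta|\big).$$
The right side is $O(D)$ in $H^{-1}$. Since $\bar g$ is bounded above and below by positive constants, the equation $-\phi'-\phi/\bar g=u$ has a solution with $\|\phi\|_{H^1}\lesssim\|u\|$. Testing against $\phi$ gives $\|r-h\|\lesssim D$.

In the formal case, $\bar g=\frac1{2\kappa}+O(\kappa^{-3})$ and $r=O(\kappa^{-1})$. So the formal term does not contribute to $\mathcal K_{-1}$, and $\ell_{-1}[\bar g]=0$ says that $\sum b_i\bar g(z_i)=-\frac12$. Thus $\mathcal K_{-1}=-\frac12\|h\|^2+O(ND)$.

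(c) The points $z_i$ contribute $O(\epsilon^2)$. For the formal term, assign weight $i+2$ to an $i$-th derivative of $q$ or $w$. By the recursion, $m_p[q]$ is homogeneous of weight $p+1$, with linear part $-2^{-p}q^{(p-1)}$.

Substitute $q=V\circ\theta+w$. The coefficient of $\kappa^{-p}$ in $r$ is then the sum of:

- $m_p[w]$;
- monomials in $w,w',\dots$ of lower weight, whose coefficients are bounded together with all derivatives;
- $m_p[V\circ\theta]-\bar m_p\circ\theta$, which is $O(\epsilon)$ in every $H^j$ because each of its terms contains $\eta$ or a derivative of $\eta$.

The formal part of the integrand of $\mathcal K_s$ is therefore a polynomial in $w,w',\dots$ of weight at most $2s+4$. We sort its terms by degree.

Terms of degree zero integrate to $O(\epsilon^2)$. Terms of degree one have coefficients that are $O(\epsilon)$ in every $H^j$. They also contribute $O(\epsilon^2)$, since $\|w\|_{H^{-1}}\lesssim\epsilon$.

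The quadratic terms of top weight contribute
$$2^{-2s-3}\sum_{i+j=2s}\int w^{(i)}w^{(j)}=(-1)^s2^{-2s-3}\|w^{(s)}\|^2 .$$
The other quadratic terms contain at most $2s-1$ derivatives. They contribute $O(\|w\|_{H^s}\|w\|_{H^{s-1}})$.

A term of degree $p\ge3$ contains at most $2s+4-2p\le2s-2$ derivatives. Integrate by parts until each factor carries at most $s-1$ of them. Then apply Hölder's inequality and $\|w^{(i)}\|_{L^p}\lesssim\|w\|_{H^{i+1/2-1/p}}$, and interpolate between $H^{-1}$ and $H^s$. The result is $O(\|w\|_{H^s}^a\,\epsilon^{p-a})$, where
$$0\le a\le\frac{2s+3-p/2}{s+1}<2 .$$

Thus every error term is $O(\|w\|_{H^s}^a\epsilon^{2-a})$ for some $a\in[0,2)$. Young's inequality and $\|w\|_{H^s}\lesssim\|w^{(s)}\|+\|w\|_{H^{-1}}$ finish the proof. ∎

## 8. Proof of Theorem 1

**Reduction.** We use the standard Moser estimate
$$\|V(\theta+\chi)-V(\theta)\|_{H^s}\lesssim\|\chi\|_{H^s}\qquad(s\ge0), \tag{8.1}$$
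valid when $\|\chi\|_\infty+\|\theta'\|_{W^{s,\infty}}\lesssim1$.

Replace $\varphi_0$ by $\varsigma*\varphi_0$ and absorb the resulting difference into $v_0$. We have $\|\varphi_0-\varsigma*\varphi_0\|_{H^s}\lesssim\|\varphi_0'\|_{H^{\max(s-1,0)}}$. By (8.1), we may therefore assume
$$\|v_0\|_{H^s}\lesssim\epsilon_s\quad(s\ge-1),\qquad\|\varphi_0'\|_{H^j}\lesssim\epsilon\quad(j\ge0).$$
The alternative in the hypothesis is preserved, so (W1) or (W2) provides the global solution.

**Smooth data.** Suppose first that $v_0\in H^\infty$. Let $\theta_0=kx+\omega t+\varphi_0$ and
$$d(t)=\inf_{\chi\in H^\infty}N(q(t),\theta_0(t)+\chi).$$
This function is upper semicontinuous, being an infimum of continuous functions, and $d(0)\lesssim\epsilon$. Fix a small $\delta_0=\delta_0(\Sigma)$ and take $\delta\ll\delta_0$. Let $I_0$ be the component of the open set $\{d<\delta_0\}$ that contains $0$.

Near each time in $I_0$, some fixed $\chi$ makes $(q,\theta_0+\chi)$ an evolving pair. Lemma 5 therefore defines a single smooth phase $\theta^\sharp$ on $I_0\times\mathbb R$. It satisfies $\theta^\sharp(t)\in\theta_0(t)+H^\infty$ and
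$$N(t):=N(q(t),\theta^\sharp(t))\lesssim\delta_0 .$$
Thus $(q,\theta^\sharp)$ is itself a small pair, and Lemma 5 gives $\|W\|_{H^1}\lesssim N$.

By Lemmas 6 and 8(a), $\mathcal E(q(t))$ and $\mathcal K_s(q(t),\theta^\sharp(t))$ are locally constant on $I_0$, hence constant. Evaluating them on the initial pair $(q(0),\theta_0(0))$ gives
$$\mathcal E\lesssim\epsilon^2,\qquad|\mathcal K_s|\lesssim\epsilon_s^2\quad(s\ge-1). \tag{8.2}$$

By (6.1), $\|W\|^2\le\|W\|_{H^1}\|W\|_{H^{-1}}\lesssim N\epsilon$. So (5.1) gives $D\lesssim(N\epsilon)^{1/2}+N^2$ for the pair $(q,\theta^\sharp)$. Lemma 8(b) now yields
$$N^2\lesssim|\mathcal K_{-1}|+ND\lesssim\epsilon^2+N^{3/2}\epsilon^{1/2}+N^3 .$$
For small $\delta_0$ the last term is absorbed, and $N\lesssim\epsilon$ on $I_0$.

Set $\varphi=\theta^\sharp-kx-\omega t$. Lemma 5 gives
$$\|\nabla_{t,x}\varphi\|_{H^j}\lesssim\epsilon,\qquad\|\varphi(0)-\varphi_0\|\lesssim\epsilon .$$
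This proves (1.1) on $I_0$. Lemma 8(c) and (8.2) prove (1.2) there.

The map $t\mapsto\varphi(t)-\varphi_0$ is Lipschitz into every $H^j$. It therefore extends to any finite endpoint $T$ of $I_0$, where it gives $d(T)\le C\epsilon<\delta_0$. This contradicts the definition of $I_0$, so $I_0=\mathbb R$. The smallness conditions do not depend on $s$ or $j$.

**General data.** Mollify $v_0$, which does not increase its Sobolev norms. By (W1) or (W2), the corresponding solutions converge to $q(t)$ in distributions for every $t$. By (1.1) and Arzelà–Ascoli, a subsequence of the phases converges locally uniformly on $\mathbb R^2$ to some $\varphi$.

Weak lower semicontinuity preserves the bounds on $w$, $\varphi_x$ and $\varphi-\varphi_0$. It also gives $\|\varphi(t)-\varphi(\tau)\|_{H^j}\lesssim\epsilon|t-\tau|$. Convolve $\varphi$ with $\varsigma$ in time. This makes it smooth and changes it by $O(\epsilon)$ in every $H^j$. By (8.1), the estimates (1.1) and (1.2) hold for the new phase.

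**Local orbital stability.** For $x_*\in I$ we have
$$\|\varphi(t)-\varphi(t,x_*)\|_{L^2(I)}\le|I|\,\|\varphi_x(t)\|\lesssim|I|\epsilon .$$
Taking $\theta=\omega t+\varphi(t,x_*)$ and using the chain rule, (1.1) and (1.2) gives (1.3). ∎

## 9. Proof of Theorem 2

Suppose that $q$ solves KdV, that $\tilde q$ has bounded spatial derivatives, and that $q-\tilde q\in C^1_tH^\infty$. The $L^2$ energy estimate reads
$$\frac d{dt}\|q-\tilde q\|\le3\|\tilde q_x\|_\infty\|q-\tilde q\|+\|\operatorname{Res}\tilde q\|. \tag{9.1}$$

**(a)** Let $q$ be a solution with $v_0\in H^\infty$. The generator of Galilean boosts, $1+6tq_x$, solves the linearization of KdV at $q$.

Take $\chi\in C_c^\infty$ with $\|\chi\|=1$, and put $\chi_\Lambda=\Lambda^{-1/2}\chi(x/\Lambda)$. For large $\Lambda$ we have $\|\chi_\Lambda\|_{H^s}\le2$. For $\tau>0$, set
$$\tilde q=q+\tau\chi_\Lambda(1+6tq_x).$$
Each term of $\operatorname{Res}\tilde q$ either contains a derivative of $\chi_\Lambda$ or is quadratic in $\chi_\Lambda$. So $\|\operatorname{Res}\tilde q\|=O(\Lambda^{-1/2})$ on bounded time intervals. Let $q_\Lambda$ be the solution with data $q(0)+\tau\chi_\Lambda$. By (9.1), $\|q_\Lambda(t)-\tilde q(t)\|\to0$ as $\Lambda\to\infty$, for each fixed $t$.

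No $V(\theta+kx)$ is constant on an interval, because it is analytic and its spectrum has a gap. By compactness, $\int_x^{x+1}Q_x^2$ is bounded below uniformly in $(t,x)$. Testing $\chi_\Lambda Q_x$ against itself, and noting that it is bounded in $H^1$, gives $\liminf_{\Lambda}\|\chi_\Lambda Q_x\|_{H^{-1}}\gtrsim1$. Also $\|\chi_\Lambda(q-Q)_x\|\to0$. Hence, for some $c_*=c_*(\Sigma)>0$,
$$\liminf_{\Lambda\to\infty}\|q_\Lambda(t)-q(t)\|_{H^{-1}}\ge\tau(c_*t-1). \tag{9.2}$$

For $K\in\mathbb N$, let $\mathcal O_K$ be the set of $v_0\in H^s$ such that $\|q(t)-Q(t)\|_{H^{-1}}>K\sigma(t)$ for some $t>K$. It is open by (W2).

To see that it is dense, fix $v_0\in H^\infty$ and $\tau>0$. Choose $t>K$ with $\tau(c_*t-1)>2K\sigma(t)$. By (9.2), for large $\Lambda$ either $v_0$ or $v_0+\tau\chi_\Lambda$ lies in $\mathcal O_K$.

By Baire's theorem, $\bigcap_K\mathcal O_K$ is a dense $G_\delta$. The claim follows from
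$$\|q-Q\|_{H^{-1}}\le\|q-V(kx+\omega t+\varphi)\|_{H^{-1}}+\|\nabla V\|_\infty\|\varphi-\varphi_0\| .$$

**(b)** Fix a nonzero $\phi\in C_c^\infty(0,1)$ with $\phi\ge0$, and fix $A>0$. Let $v_0=A\lambda\,\phi(x)\cos\lambda x$. Since $s<-1$, we have $\|v_0\|_{H^s}\to0$ as $\lambda\to\infty$. The constants below may depend on $A$ and $\phi$.

Put $\chi=A\phi(x+3\lambda^2t)$, $\Xi=\lambda x+\lambda^3t$, and
$$\tilde q=Q+\lambda\chi\cos\Xi-\tfrac12\chi^2\cos2\Xi .$$
Up to errors of size $O(\lambda^2)$ in $L^2$, direct computation gives
$$(\partial_t+\partial_x^3)(\lambda\chi\cos\Xi)=0,$$
$$(\partial_t+\partial_x^3)\big(-\tfrac12\chi^2\cos2\Xi\big)=-3\lambda^3\chi^2\sin2\Xi=3\partial_x\big[(\lambda\chi\cos\Xi)^2\big].$$
All remaining terms of $\operatorname{Res}\tilde q$ are also $O(\lambda^2)$ in $L^2$. Moreover $\|\tilde q_x\|_\infty=O(\lambda^2)$ and $\|q(0)-\tilde q(0)\|=O(1)$. So (9.1) gives
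$$v:=q-Q=\lambda\chi\cos\Xi+O_{L^2}(1)\qquad\text{for }0\le t\le\lambda^{-2}.$$

On this time interval,
$$\begin{aligned}
\frac d{dt}\int\phi v&=\int\big(\phi'''v-6\phi'Qv-3\phi'v^2\big)\\
&=-\tfrac32\lambda^2\int\phi'\chi^2+O(\lambda)=\frac12\frac d{dt}\int\phi\chi^2+O(\lambda).
\end{aligned}$$
At $t=\lambda^{-2}$ the supports of $\phi$ and $\chi$ are disjoint. Since $\int\phi v_0\to0$, we obtain
$$\int\phi\,v(\lambda^{-2})\to-\tfrac12A^2\int\phi^3\qquad(\lambda\to\infty).$$
Thus, uniformly over measurable $\theta$,
$$\|\phi\|_{H^{-s}}\,\|q(\lambda^{-2})-V\circ\theta\|_{H^s}\ge\tfrac12A^2\int\phi^3-2\|V\|_\infty\|\phi\|_{L^1}-o(1).$$
Choose $A$ large, and then $\lambda$ large. ∎

## References

- [ABS] J. Angulo Pava, J. Bona, M. Scialom, *Stability of cnoidal waves*, Adv. Differential Equations 11 (2006).
- [BdR] E. Bukieda, B. de Rijk, *Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations*, arXiv:2607.08401.
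- [BLN] J. Bona, Y. Liu, N. Nguyen, *Stability of solitary waves in higher-order Sobolev spaces*, Commun. Math. Sci. 2 (2004).
- [DK] B. Deconinck, T. Kapitula, *The orbital stability of the cnoidal waves of the Korteweg–de Vries equation*, Phys. Lett. A 374 (2010).
- [DKS] D. Damanik, R. Killip, B. Simon, *Perturbations of orthogonal polynomials with periodic recursion coefficients*, Ann. of Math. 171 (2010).
- [DMN] B. Dubrovin, V. Matveev, S. Novikov, *Non-linear equations of Korteweg–de Vries type, finite-zone linear operators, and Abelian varieties*, Russian Math. Surveys 31 (1976).
- [GH] F. Gesztesy, H. Holden, *Soliton Equations and Their Algebro-Geometric Solutions, Vol. I*, Cambridge University Press, 2003.
- [KS] R. Killip, B. Simon, *Sum rules for Jacobi matrices and their applications to spectral theory*, Ann. of Math. 158 (2003).
- [KV1] R. Killip, M. Vişan, *KdV is wellposed in $H^{-1}$*, Ann. of Math. 190 (2019).
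- [KV2] R. Killip, M. Vişan, *Orbital stability of KdV multisolitons in $H^{-1}$*, Comm. Math. Phys. 389 (2022).
- [L] T. Laurens, *Global well-posedness for $H^{-1}(\mathbb R)$ perturbations of KdV with exotic spatial asymptotics*, arXiv:2104.11346.
- [McK] H. McKean, *Stability for the Korteweg–de Vries equation*, Comm. Pure Appl. Math. 30 (1977).
- [Mo] L. Molinet, *A note on ill-posedness for the KdV equation*, arXiv:1004.3133.
- [MT] A. Mikikits-Leitner, G. Teschl, *Long-time asymptotics of perturbed finite-gap Korteweg–de Vries solutions*, J. Anal. Math. 116 (2012).
- [Mu] D. Mumford, *Tata Lectures on Theta II*, Birkhäuser, 1984.
- [ND] M. Nivala, B. Deconinck, *Periodic finite-genus solutions of the KdV equation are orbitally stable*, Physica D 239 (2010).
- [P] J. M. Palacios, *Local well-posedness for the gKdV equation on the background of a bounded function*, arXiv:2104.15126.
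- [R] L. M. Rodrigues, *Linear asymptotic stability and modulation behavior near periodic waves of the Korteweg–de Vries equation*, J. Funct. Anal. 274 (2018).
- [Y] P. Yuditskii, *Killip–Simon problem and Jacobi flow on GMP matrices*, arXiv:1505.00972.
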